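# Absolutely continuous spectrum on trees without independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the absolutely continuous spectrum of a stationary Jacobi operator on a tree with at least three ends is stable under all stationary perturbations. No independence, regularity or moment condition is needed, and the unperturbed operator may be strongly disordered. The condition on the ends is optimal. We also prove stability of the free spectrum on the product of a regular tree with any finite graph, and show that on trees of large degree every stationary potential of the order of the bandwidth leaves absolutely continuous spectrum.

## Introduction

Klein [K] proved that the weakly disordered Anderson model on a regular tree has absolutely continuous spectrum. There are now several other proofs [ASW, FHS1, JLW], and extensions to trees of finite cone type [KLW] and to random trees [B1, AB, BO2]. Froese, Halasan and Hasler [FHH] introduced loops by taking the product of a tree with a two-vertex graph, and Klein and Sadel [KS] allowed any finite cross-section. Both papers work at energies where all transverse channels are open. The spectrum beyond the free band and the mobility edge are studied in [AW, DS, AgL]. Recent preprints treat the hyperbolic square lattice [BO1] and $\mathbb Z^d$, $d\ge3$ [O].

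These results assume that the disorder is independent or, as in [ASW, FHS2], that its correlations obey a specific condition. There are good reasons to expect that some such assumption is necessary. On a tree, an arbitrarily weak radial potential can produce pure point spectrum [ASW]. On $\mathbb Z^d$ the same is true of the stationary potential $v_1(x_1)+\dots+v_d(x_d)$ built from i.i.d. sequences. On $\mathbb Z$, singular spectrum is generic among ergodic potentials [AD].

We show that on a branching tree stationarity alone is enough. Moreover, stability holds at every stationary operator, whereas the earlier stability theorems known to us perturb an explicitly solvable one. Thus having absolutely continuous spectrum is an open condition. This is a spectral counterpart of the absence of critical percolation on nonamenable groups [BLPS]. Since a finite graph seen from a uniformly chosen vertex is stationary, the results also apply to arbitrary deterministic potentials on graphs of large girth.

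Our starting point is the idea of Aizenman, Sims and Warzel [ASW] of combining harmonicity of the Lyapunov exponent with Jensen's inequality for the currents. They finish the argument using the weak dependence of different branches. We use instead that each edge can be crossed in both directions. The currents determine the modulus of the amplitude for a round trip, analyticity then determines its phase, and these amplitudes determine the Green function. To work at a general operator we weight the edges by transmission probabilities. Related weights appear in [AS].

Our conclusions hold outside a set of small spectral measure. We do not obtain pure absolute continuity on an interval, or explicit thresholds. For products with a finite graph we treat only perturbations of the free operator.

## The model and the main results

Let $T$ be a locally finite tree with root $o$. On $\ell^2(T;\mathbb C^m)$ consider
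$$
(H\psi)(x)=V_x\psi(x)+\sum_{y\sim x}a_{xy}\psi(y),
$$
where $a_{xy}=a_{yx}>0$ and the $V_x$ are Hermitian $m\times m$ matrices. The tree and the coefficients are random. We call $H$ *stationary* if it is unimodular in the sense of [AL], that is, if the mass transport identity
$$
\mathbb E\sum_x F(H,o,x)=\mathbb E\sum_x F(H,x,o)\tag{1}
$$
holds for every measurable $F\ge0$ invariant under isomorphisms. Examples are potentials on a regular tree with an automorphism invariant law, percolation clusters, Poisson Galton–Watson trees, and all trees arising as local limits of finite weighted graphs.

By (1), a property that holds almost surely at the root holds almost surely at every vertex. The bounded equivariant random operators form a von Neumann algebra with the finite trace $\tau(S)=\mathbb E\operatorname{tr}S(o,o)$ [AL]. The closure of $H$ is symmetric and affiliated with this algebra, so $H$ is almost surely essentially self-adjoint on finitely supported functions (see [B2]).

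Write $G(x,y;z)$ for the kernel of $(H-z)^{-1}$ and $G_x=G(x,x)$. Let $\mu$ be the trace of the spectral measure at $o$. Its absolutely continuous part has density $\rho(E)=\pi^{-1}\operatorname{Im}\operatorname{tr}G_o(E+i0)$.

We write $H_n\to H$ if the operators are defined on one probability space and, almost surely, each ball about $o$ in $T_n$ eventually coincides with that in $T$ and the coefficients on it converge. By Skorokhod's theorem, every sequence converging in the Benjamini–Schramm sense can be realized in this way. The coupling need not be stationary. Convergence *in measure* refers to the product of the probability measure with Lebesgue measure on bounded intervals.

**Theorem 1.** *Let $m=1$ and let $H$ be stationary. The following are equivalent.*

(i) *Almost surely, $T$ has at least three ends or $\mu$ is singular.*

(ii) *For every sequence of stationary operators $H_n\to H$, we have $G^n_o(E+i0)\to G_o(E+i0)$ in measure.*

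In particular, under (i), for every compact interval $I$,
$$
\mathbb E\big|\{E\in I:\rho>0,\ \rho_n=0\}\big|\to0,\qquad
\limsup_n\mathbb E\,\mu_{n,\rm sing}(I)\le\mathbb E\,\mu_{\rm sing}(I).\tag{2}
$$
The second statement follows from Fatou's lemma and the weak convergence of $\mu_n$. This applies, for example, to the absolutely continuous spectrum found in [AW, AgL], perturbed by a weak potential with arbitrary stationary correlations. Exceptional energies cannot be avoided: on a regular tree the staggered potential $\pm\delta$, with a random overall sign, opens the gap $(-\delta,\delta)$.

**Corollary 2.** *The order parameter $\Theta=\mathbb E\int\min(1,\rho(E))\,dE$ is a continuous function of*

(i) *the single-site law, in the weak topology, for the Anderson model on a regular tree of degree at least three;*

(ii) *the retention probability, for the adjacency operator of the percolation cluster on such a tree;*

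(iii) *the mean degree, for the adjacency operator of the Poisson Galton–Watson tree.*

*In each case the set of parameters for which absolutely continuous spectrum occurs is open. In particular, there is none at a transition point.*

Next let $T$ be regular of degree $K+1$, $K\ge2$, and let $H_0$ be the operator with $a_{xy}=1$ and $V_x=A$, a fixed Hermitian matrix with eigenvalues $\alpha_1,\dots,\alpha_m$. If $A$ is the adjacency matrix of a finite graph, then $H_0$ is the adjacency operator of the product of $T$ with that graph. Its measure $\mu_0$ is absolutely continuous, with support $\bigcup_j[\alpha_j-2\sqrt K,\alpha_j+2\sqrt K]$.

**Theorem 3.** *For every $\epsilon>0$ there is $\delta>0$ such that, for every stationary matrix potential $W$ with $\mathbb P(\|W_o\|>\delta)\le\delta$, the operator $H_0+W$ satisfies*
$$\mathbb E\,\|\mu-\mu_0\|_{TV}\le\epsilon .$$

This covers the whole free spectrum, including energies with closed channels. It has a deterministic consequence, in which it is essential that $\delta$ does not depend on $\theta$.

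**Corollary 4.** *Let $X_N$ be finite $(K+1)$-regular graphs with girth tending to infinity. Add to the operator corresponding to $H_0$ on $\ell^2(X_N;\mathbb C^m)$ any potential bounded by the $\delta$ of Theorem 3. Then for any orthonormal eigenbases $(\psi_j)$ and every $\theta>0$,*
$$
\limsup_N\frac1{|X_N|}\sum_j\ \sum_{x:\,|\psi_j(x)|\ge\theta}|\psi_j(x)|^2\le\epsilon .
$$

Our last result needs no unperturbed operator.

**Theorem 5.** *For all $B,\epsilon>0$ there is $\beta>0$ such that every stationary operator with $m=1$, $|V_x|\le B$, $\sum_ya_{xy}^2\le1$ and $a_{xy}\le\beta$ satisfies*
$$\mathbb E\int|E-V_o|\,d\mu_{\rm sing}(E)\le\epsilon .$$

The weight is needed because biregular trees with unequal degrees have an eigenvalue at zero. Under these hypotheses $\|H\|\le B+2$ and $\int(E-V_o)^2d\mu=\sum_ya_{oy}^2$. After rescaling, the theorem therefore has the following consequence. Fix $B$ and let $K$ be large. Then on every stationary tree with degrees in $[K,BK]$, the adjacency operator plus any stationary potential bounded by $B\sqrt K$ has absolutely continuous spectrum. This holds almost surely, since conditioning on its failure preserves stationarity.

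## Reduction to a fixed point problem

For a directed edge $e=(x,y)$ put $\bar e=(y,x)$. The edges $f\ne\bar e$ leaving $y$ are the *continuations* of $e$, and we write $f\succ e$. Delete the edge, restrict $H$ to the component of $y$, and let $Z_e(z)$ be the Green function of this restriction at $y$. The Schur complement formula gives
$$
Z_e^{-1}=V_y-z-\sum_{f\succ e}a_f^2Z_f,\qquad G_x^{-1}=V_x-z-\sum_{f\text{ from }x}a_f^2Z_f .\tag{3}
$$
If $e_1,\dots,e_l$ is the path from $x$ to $y$, then
$$
G(y,x)=(-a_{e_l}Z_{e_l})\cdots(-a_{e_1}Z_{e_1})\,G_x .\tag{4}
$$

Let $\nu$ be the standard Cauchy law, and let $H^p$ denote the Hardy spaces of the disk transplanted to the upper half plane, with boundary measure $\nu$. We use their standard properties [Ga]. Every matrix Herglotz function $h$ lies in $H^{1/2}$, and
$$
\int\|h(E+i\eta)\|^{1/2}d\nu(E)\le C_m\|h(i+i\eta)\|^{1/2}.\tag{5}
$$
For scalars this follows from $|h|^{1/2}\le\sqrt2\operatorname{Re}(-ih)^{1/2}$, and for matrices by polarization. It applies to $Z_e$, $G_x$ and their negative inverses. Their boundary values are therefore finite and invertible for almost every $E$.

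When $m=1$, define the current $Y_e=a_e^2\operatorname{Im}Z_e$ and the round trip amplitude $\xi_e=a_e^2Z_eZ_{\bar e}$. From (3),
$$
Y_e=a_e^2|Z_e|^2\Big(\operatorname{Im}z+\sum_{f\succ e}Y_f\Big),\qquad Z_{\bar e}=(1-\xi_e)G_x .\tag{6}
$$
Multiplying the first identity for $e$ and for $\bar e$ gives, whenever $Y_e,Y_{\bar e}>0$,
$$
|\xi_e|^2=\frac{q_e\,q_{\bar e}}{(1-q_e)(1-q_{\bar e})},\qquad q_e=\frac{Y_e}{\operatorname{Im}z+\sum_{f\text{ from }x}Y_f}.\tag{7}
$$

Now let $H_n\to H$, and write $\omega$ for the whole random sequence. Since finitely supported functions form a core, $Z^n_e\to Z_e$ locally uniformly in the upper half plane. Let $E$ be independent of $\omega$ with law $\nu$. Choose $\eta_n\downarrow0$ so quickly that $G^n_o(E+i\eta_n)-G^n_o(E+i0)\to0$ in probability.

Decorate $T_n$ with the values $Z^n_e(E+i\eta_n)$. If $m=1$, also record the ratios $Y^n_f/Y^n_e\in[0,\infty]$ at $E+i\eta_n$ for all edges $e,f$ leaving a common vertex. Call this decoration $D_n$. By (5), each $Z_e^n(E+i\eta_n)$ is tight in the invertible matrices. So along a subsequence $(\omega,E,D_n)$ converges in law to some $(\omega,E,D)$. Since the law of $(\omega,E)$ is fixed,
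$$
\mathbb E\,g(\omega,E,D_n)\to\mathbb E\,g(\omega,E,D)\tag{8}
$$
for every bounded measurable $g$ that is continuous in its last argument. Unimodularity passes to weak limits [AL], so (1) holds for $H$ decorated with $E$ and $D$.

Let $\zeta_e$ be the limit of $Z_e^n(E+i\eta_n)$. It is invertible, $\operatorname{Im}\zeta_e\ge0$, and
$$
\zeta_e^{-1}=V_y-E-\sum_{f\succ e}a_f^2\zeta_f .\tag{9}
$$
This equation can have many stationary solutions, including real ones, and we must show that $\zeta$ is the correct one. Write $\langle\cdot\rangle$ for conditional expectation given $(\omega,E)$. Quantities belonging to $H$ are evaluated at $E+i0$ unless we say otherwise.

**Proposition 6.** (i) *The variable $\log|\det\zeta_e/\det Z_e|$ has conditional mean zero and conditional variance at most $m^2\pi^2$.*

(ii) *Let $F$ be a polynomial, which may depend measurably on $\omega$, in the entries of finitely many of the matrices $\zeta_e$, $\zeta_e^{-1}$, $(\zeta_e+i)^{-1}$. Suppose $|F(\zeta)|\le b(\omega,E)$ almost surely, with $\log b(\omega,\cdot)\in L^1(\nu)$. Then $\langle F(\zeta)\rangle=F(Z)$.*

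(iii) *If $Z_ev=\gamma v$ with $\gamma$ real, then $\zeta_ev=\zeta_e^*v=\gamma v$.*

The *core* of $T$ is the union of its doubly infinite paths. It is a subtree without leaves. If $T$ has at least three ends, the core is nonempty and is not a line, and the rest of $T$ consists of finite trees attached to it. The next lemma is a version of the familiar fact that no end of such a tree can be chosen invariantly.

**Lemma 7.** *In a decorated stationary tree with at least three ends, let $\mathcal S$ be an equivariant set of directed core edges. Suppose that $e\in\mathcal S$ implies $\bar e\notin\mathcal S$ and $f\in\mathcal S$ for every core edge $f\succ e$. Then $\mathcal S$ is almost surely empty.*

**Proposition 8.** *Let $m=1$. On the event that $T$ has at least three ends, $\zeta_e=Z_e$ for all $e$, almost surely.*

In the next three propositions $H=H_0$ and $H_n=H_0+W_n$. Then $Z_e$ is a function of $A$ whose eigenvalues $\gamma_j$ solve $\gamma_j^{-1}+K\gamma_j=\alpha_j-E$. Channel $j$ is *open* if $|\alpha_j-E|<2\sqrt K$, and then $|\gamma_j|=K^{-1/2}$. Otherwise $\gamma_j$ is real and $|\gamma_j|\le K^{-1/2}$. Put $U_e=\sqrt K\,\zeta_e$.

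**Proposition 9.** *With $\operatorname{av}$ denoting the average over non-backtracking paths $e_1,\dots,e_l$ from $o$,*
$$\mathbb E\operatorname{av}\|U_{e_l}\cdots U_{e_1}\|^{1/4}\le C(l+1)^{1/4}.$$

**Proposition 10.** *Almost surely, for every closed walk $e_1,\dots,e_l$ in $T$,*
$$
\operatorname{tr}\zeta_{e_l}\cdots\zeta_{e_1}=\sum_j\gamma_j^{\,l}.\tag{10}
$$

**Proposition 11.** *Suppose $2E\ne\alpha_i+\alpha_j$ for all $i,j$, and let invertible matrices $\zeta_e$ satisfy (9) and (10). Then, after reordering the channels, there is a basis in which $A$ and all $\zeta_e$ are upper triangular, with diagonals $(\alpha_j)$ and $(\gamma_j)$.*

Given these propositions we can prove Theorems 1 and 3 and their corollaries.

*Proof of Theorem 1.* Assume (i). If $\mu$ is singular, then $G_o$ is real for almost every $E$. By (3), so is $Z_e$ for each $e$ leaving $o$, and Proposition 6(iii) gives $\zeta_e=Z_e$. If $T$ has at least three ends, Proposition 8 gives the same. By (8), $Z_e^n(E+i\eta_n)\to Z_e$ in probability for these edges, and hence $G_o^n\to G_o$ in probability. Every subsequence has a further subsequence to which this applies, so (ii) follows.

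Conversely, let $H_n$ be the restriction of $H$ to the cluster of $o$ in Bernoulli bond percolation with parameter $1-1/n$, coupled monotonically. These operators are stationary and converge to $H$. If $T$ has at most two ends, the clusters are finite and $\rho_n=0$. So (ii) forces $\rho=0$ on that event. ∎

*Proof of Corollary 2.* In each family the law depends continuously on the parameter, and the tree is almost surely finite or has infinitely many ends. So $\rho_n\to\rho$ in measure along convergent sequences of parameters. Large energies contribute uniformly little to $\Theta$, because the measures $\mathbb E\mu_n$ are tight. Finally, absolutely continuous spectrum occurs with positive probability exactly when it does so at the root, that is, when $\Theta>0$. ∎

*Proof of Theorem 3.* Suppose $W_n$ are counterexamples with $\delta\to0$. By (1) they tend to zero in probability on every ball, so we may assume $H_0+W_n\to H_0$. By Propositions 10 and 11, the matrix $A-E-\sum_{e\text{ from }o}\zeta_e$ has eigenvalues $\gamma_j^{-1}-\gamma_j\neq0$, the same as $G_o^{-1}$. Hence $\operatorname{tr}G_o^n\to\operatorname{tr}G_o$ in measure along a subsequence. Since $\mu_0$ is absolutely continuous and has the same total mass as $\mu_n$,
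$$\mathbb E\|\mu_n-\mu_0\|_{TV}=2\,\mathbb E\int(\rho_0-\rho_n)_+\,dE\to0,$$
a contradiction. ∎

*Proof of Corollary 4.* For fixed $x$, the sum over $j$ is at most the total mass of the atoms of size at least $\theta^2$ in the spectral measure at $x$. This is a bounded, weakly upper semicontinuous function of the measure. Choose $x$ uniformly. Along subsequences the operators converge locally to some $H_0+W$ with $W$ stationary and $\|W_o\|\le\delta$. So the upper limit is at most $\mathbb E\mu_{\rm sing}(\mathbb R)\le\epsilon$. ∎

## Proofs

Two kinds of information constrain $\zeta$. Analyticity in the energy gives the mean value identities of Proposition 6, while stationarity of the approximating operators gives inequalities. The identities force equality in the inequalities. We carry this out first for scalars and then for matrices. The section ends with the proof of Theorem 5, which uses the same comparison at a small positive distance from the real axis.

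*Proof of Proposition 6.* We regard $Z_e^n(z+i\eta_n)$ as an analytic function of $z$ for fixed $\omega$.

(i) The functions $L_n=\operatorname{tr}\log Z_e^n(\cdot+i\eta_n)$ have imaginary parts in $[0,m\pi]$ and converge pointwise to $L=\operatorname{tr}\log Z_e$. By the M. Riesz theorem they are bounded in every $H^p$, $p<\infty$. Thus $L_n\to L$ and $L_n^2\to L^2$ weakly in $L^2(\nu)$. The bounds are uniform on sets of $\omega$ with probability arbitrarily close to one, and on those sets (8) extends to $L_n$ and $L_n^2$ by uniform integrability.

So $X=\operatorname{tr}\log\zeta_e-L$ satisfies $\langle X\rangle=\langle X^2\rangle=0$. Its real and imaginary parts therefore have mean zero and equal variances, and $|\operatorname{Im}X|\le m\pi$.

(ii) Let $h$ be an outer function with modulus $b(\omega,\cdot)$, and put $F_n=F(Z^n(\cdot+i\eta_n))/h$. By (5) and Hölder's inequality, $hF_n$ is bounded in some $H^p$, $p>0$. So $F_n$ is in the Smirnov class, and $u_n=\log_+|F_n|$ is uniformly integrable in $E$. By (8), $u_n\to0$ in probability. Along a further subsequence, $\int u_n\,d\nu\to0$ almost surely.

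As in the Khinchin–Ostrowski theorem, let $O_n$ be outer with modulus $e^{-u_n}$ and $O_n(i)>0$. Then $|O_n|\le1$ and $O_n(i)\to1$, so $O_n\to1$ pointwise and in $L^2(\nu)$. The analytic functions $O_nF_n$ are bounded by one and converge pointwise to $F(Z)/h$. Their boundary values therefore converge weakly to $F(Z)/h$. By (8), the same weak limit equals $\langle F(\zeta)\rangle/h$.

(iii) The matrix $C=1-2i(\zeta_e+i)^{-1}$ is a contraction. By (ii), $\langle C\rangle v=wv$, where $w=(\gamma-i)/(\gamma+i)$ has modulus one. Strict convexity of the Euclidean ball gives $Cv=wv$. Since $C$ is a contraction, also $C^*v=\bar wv$. ∎

*Proof of Lemma 7.* At most one edge of $\mathcal S$ enters any vertex, since if $e\ne f$ both did, then $\bar f\succ e$ would belong to $\mathcal S$. If one enters a vertex of core degree $d$, then $d-1\ge1$ leave it. So at each vertex at least as many edges of $\mathcal S$ leave as enter.

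By (1) the two numbers have the same finite expectation, so they are equal everywhere. Every vertex touched by $\mathcal S$ then has core degree two, and both its core neighbors are touched. If $\mathcal S$ were nonempty, the core would be a line. ∎

*Proof of Proposition 8.* If all $Y_e$ vanish, the claim follows from Proposition 6(iii). Let $\mathcal D$ be the event that $T$ has at least three ends and some $Y_e$ is positive. It does not depend on the root. In the first two steps we work on $\mathcal D$.

**The currents**

By (6), $Y_e=0$ exactly when $Y_f=0$ for all $f\succ e$. If $Y_e=Y_{\bar e}=0$, then the currents vanish on all edges pointing away from $e$, and by induction on the distance also on those pointing towards it. This is excluded on $\mathcal D$. Lemma 7 now shows that $Y_e>0$ on every directed core edge. An edge leading into a finite branch carries no current. So (7) holds on the core, and the $q_e$ sum to one over the core edges leaving a core vertex.

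For a core edge $e$ of $T$ leaving $x$, put
$$p_e^n=\Big(\sum_fY^n_f/Y^n_e\Big)^{-1},$$
where $f$ runs over the core edges of $T$ leaving $x$. This is a continuous function of the decoration. Let $p_e$ be the same function of $D$. It is equivariant, and the $p_e$ sum to one at each core vertex. Put $\xi'_e=a_e^2\zeta_e\zeta_{\bar e}\ne0$. Since $p^n_e\ge q_e^n$, identity (7) for $H_n$ gives in the limit
$$
|\xi_e'|^2(1-p_e)(1-p_{\bar e})\le p_e\,p_{\bar e}.\tag{11}
$$
If $p_e=0$, then $p_{\bar e}=1$, and so $p_f=0$ for all core edges $f\succ e$. By Lemma 7 this does not happen. Hence $0<p_e<1$ throughout the core.

**An entropy identity**

For distinct core edges $e,f$ leaving $x$, define
$$
r_e=\log\frac{p_e(1-q_e)}{q_e(1-p_e)},\qquad R_{ef}=\frac{p_f(1-q_e)}{q_f(1-p_e)},\qquad \phi_e=\log\Big|\frac{\xi'_e}{\xi_e}\Big|^2 .
$$
Then $r_e+r_f=\log(R_{ef}R_{fe})$. By (7) and (11), $\sigma_e=r_e+r_{\bar e}-\phi_e\ge0$.

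Introduce the weights $t_{ef}=|G_x|^2Y_eY_f$. Their sum at $x$ is at most one, because $\sum_eY_e=-\operatorname{Im}G_x^{-1}$. By (6),
$$
t_e:=\sum_{f\ne e}t_{ef}=\frac{Y_eY_{\bar e}}{a_e^2|1-\xi_e|^2}=t_{\bar e},\qquad \sum_{f\ne e}t_{ef}R_{ef}=t_e .
$$
Define a finite measure by $\mathbb Q[g]=\mathbb E\,1_{\mathcal D}\sum_{e\ne f}t_{ef}\,g_{ef}$, where the sum is over core edges leaving $o$. Since $t_e=t_{\bar e}$ and $t_{ef}=t_{fe}$, identity (1) shows that $r_{\bar e}$ and $r_f$ have the same distribution under $\mathbb Q$. With $\Phi(R)=R-1-\log R\ge0$, we have
$$
r_{\bar e}-r_f=\big[\sigma_e+\Phi(R_{ef})+\Phi(R_{fe})\big]+\big[\phi_e+2-R_{ef}-R_{fe}\big].\tag{12}
$$
The first bracket is nonnegative. The second is integrable with integral zero. Here we use Proposition 6(i) and the fact that the weights depend only on $(\omega,E)$.

We do not know that $r_e$ is integrable, so truncate $r_{\bar e}$ and $r_f$ to $[-M,M]$. The difference of the truncations has integral zero. It is bounded below by minus the negative part of the second bracket. Fatou's lemma as $M\to\infty$ gives $\mathbb Q[r_{\bar e}-r_f]\le0$. Thus the first bracket in (12) vanishes, and
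$$
\phi_e=r_e+r_{\bar e},\qquad r_e+r_f=0\tag{13}
$$
for all distinct core edges $e,f$ leaving any vertex.

**From moduli to values**

Call a vertex of core degree at least three a *branch point*. Every ray in the core meets a branch point, by Lemma 7 applied to the set of edges beyond which there is none.

Let $x$ be a branch point. For a core edge $e$ leaving $x$, let $y(e)$ be the next branch point in that direction. Let $\Xi_e$ and $\Xi'_e$ be the products of $\xi$ and $\xi'$ along the path from $x$ to $y(e)$. By (13), $r$ vanishes on edges leaving a branch point, and its two values cancel at a vertex of core degree two. Summing $\phi$ along the path gives $|\Xi_e'|=|\Xi_e|$.

This equality also holds when all currents vanish, so it holds for almost every $E$. Proposition 6(ii) with $b=|\Xi_e|$ gives $\langle\Xi'_e\rangle=\Xi_e$. A random variable on a circle whose mean lies on that circle is constant. Therefore $\Xi'_e=\Xi_e$, and $\Xi^n_e\to\Xi_e$ in probability.

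Deleting the vertices $y(e)$ leaves $x$ in a finite component $\Lambda$. Let $G_x^\Lambda$ and $Z_e^\Lambda$ refer to the restriction of $H$ to $\Lambda$, with $Z^\Lambda_e=0$ if $y(e)\sim x$. By (4), deleting the single vertex $y=y(e)$ changes $G_x$ to
$$G_x-G(x,y)G(y,x)/G_y=(1-\Xi_e)G_x .$$
In particular $\Xi_e\ne1$ for almost every $E$. Taking reciprocals and using (3), and then summing over the core edges leaving $x$, we get
$$
a_e^2(Z_e-Z_e^\Lambda)=\frac1{G_x}\,\frac{\Xi_e}{1-\Xi_e},\qquad
G_x=G_x^\Lambda\Big(1+\sum_e\frac{\Xi_e}{1-\Xi_e}\Big).
$$
The same identities hold for $H_n$ when $n$ is large. The quantities belonging to $\Lambda$ converge at all but finitely many $E$. The second identity now gives $G^n_x\to G_x$ in probability, and the first gives $\zeta_e=Z_e$ for the core edges leaving $x$.

Every ray in $T$ meets a branch point. By König's lemma, each remaining $\zeta_e$ is obtained from the ones just found by finitely many applications of (9). Since $Z$ satisfies the same recursion, $\zeta=Z$. ∎

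*Proof of Proposition 9.* Fix $n$ and let $P=\operatorname{Im}(H_n-\lambda-i\eta)^{-1}\ge0$, with $\lambda$ real. Define an equivariant operator by $S(x,y)=P(x,y)/\|P(x,y)\|_{HS}$ if $d(x,y)=l$ and $P(x,y)\neq0$, and $S(x,y)=0$ otherwise. Its norm is at most that of the distance $l$ adjacency operator of $T$, which is at most $C(l+1)K^{l/2}$ [H]. Since $\tau$ is a trace,
$$
\mathbb E\sum_{d(o,x)=l}\|P(x,o)\|_{HS}=\tau(S^*P)\le C(l+1)K^{l/2}\,\tau(P).
$$
Integrate over $\lambda$, using $\int\tau(P)\,d\lambda=\pi m$, and let $\eta\to0$. For the matrix spectral measures $\mu^n_{xo}$ this gives
$$\mathbb E\operatorname{av}\|\mu^n_{xo}\|_{TV}\le C(l+1)K^{-l/2}.$$
Split each entry of $\mu^n_{xo}$ into four positive measures and apply (5). The result is
$$\mathbb E\operatorname{av}\|K^{l/2}G^n(x,o;E+i\eta_n)\|^{1/2}\le C(l+1)^{1/2}.$$
Put $b=1+\|A-E-\sum_{e\text{ from }o}\zeta_e\|$. By (4) and Fatou's lemma,
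$$\mathbb E\operatorname{av}\big(\|U_{e_l}\cdots U_{e_1}\|/b\big)^{1/2}\le C(l+1)^{1/2}.$$
Also $\mathbb E\,b^{1/2}<\infty$, by (5) and $\|Z^n_e(i+i\eta_n)\|\le1$. The Cauchy–Schwarz inequality completes the proof. ∎

*Proof of Proposition 10.* By Proposition 6(iii), each $\zeta_e$ equals $Z_e$ on the closed channels and preserves the span $\mathcal O$ of the open ones. In the first two steps we restrict $U_e$ to $\mathcal O$. Proposition 6(i) then gives $\langle\log|\det U_e|\rangle=0$.

**Gauges**

A *gauge* is a continuous subadditive function $N$ on $\mathcal O$, positive away from zero, with $N(cv)=|c|^{1/4}N(v)$. Put $I(N)=\log\int_{\mathcal O}e^{-N(v)}dv$. We use two inequalities:

(a) if $N'\le N$, then $I(N')\ge I(N)$;

(b) if $N$ is the average of $N_1,\dots,N_K$, then $\operatorname{av}I(N_j)\ge I(N)$, by Hölder's inequality.

Both are stable. If the difference of the two sides tends to zero along a sequence, then $N'/N\to1$, respectively $N_j/N\to1$, uniformly on $\mathcal O\setminus\{0\}$.

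To see this, note that the differences are unchanged by a linear change of variables. Choose a basis of maximal determinant in $\{N\le1\}$. In its coordinates,
$$\max_i|v_i|^{1/4}\le N(v)\le\sum_i|v_i|^{1/4}.$$
All the gauges involved are at most $KN$, so they are equicontinuous by subadditivity. Pass to locally uniform limits. Then $I(N)$ converges by dominated convergence, and Fatou's lemma shows that the limits satisfy (a) or (b) with equality. In (a) this forces $N'=N$. In (b) it forces the functions $e^{-N_j}$ to be proportional, and they agree at zero. This proves stability.

**Spectrum on the unit circle**

For $0<u<1$ define
$$
N_e(v)=\sum_{l\ge0}u^l\operatorname{av}|U_{e_l}\cdots U_{e_1}v|^{1/4},
$$
where the average is over non-backtracking paths with $e_1=e$, and the term $l=0$ is $|v|^{1/4}$. By Proposition 9 this is a gauge, and $I(N_e)$ is integrable. With $\bar N_e=\operatorname{av}_{f\succ e}N_f$, we have $N_e\ge u\,\bar N_e\circ U_e$. The corresponding differences in (a) and (b) add up to
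$$
\operatorname{av}_{f\succ e}I(N_f)-I(N_e)-2\log|\det U_e|+8\dim\mathcal O\,\log(1/u).
$$
Sum over the edges leaving $o$ and take expectations. The first two terms cancel by (1), and the third has mean zero. So along a sequence $u\to1$, both differences tend to zero almost surely at every edge.

Any two edges leaving a vertex continue a common edge, because $K\ge2$. Stability therefore gives
$$N_g(U_ev)/N_e(v)\to1$$
uniformly in $v\ne0$, for every edge $g$ leaving the endpoint of $e$, *including* $g=\bar e$. For the product $M=U_{e_l}\cdots U_{e_1}$ along a closed walk it follows that $N_{e_1}(Mv)/N_{e_1}(v)\to1$. Taking $v$ to be an eigenvector shows that all eigenvalues of $M$ on $\mathcal O$ have modulus one.

**Traces**

Return to $\mathbb C^m$ and put $X=\operatorname{tr}M|_{\mathcal O}$. Then $\operatorname{tr}M=X+c$ and $\operatorname{tr}M^{-1}=\bar X+c'$, where $c,c'$ come from the closed channels and depend only on $E$. Both traces are bounded by $C_l(1+|E|)^l$. Apply Proposition 6(ii) to each of them and to their product. This gives $\langle|X|^2\rangle=|\langle X\rangle|^2$. Hence $\operatorname{tr}M=\langle\operatorname{tr}M\rangle=K^{l/2}\sum_j\gamma_j^l$. ∎

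*Proof of Proposition 11.* Let $\mathcal A$ be the unital algebra spanned by the products $\zeta_{e_l}\cdots\zeta_{e_1}$ along closed walks at $o$. Differences of products of equal length span a two-sided ideal $\mathcal J$, on which the trace vanishes by (10). Its elements are therefore nilpotent, so they have a nonzero common kernel. This kernel is $\mathcal A$-invariant.

Fix $e$ leaving $o$, and choose in this kernel an eigenvector $v$ of $\zeta_{\bar e}\zeta_e$. By (10), its eigenvalue is $\gamma^2$ for some $\gamma=\gamma_j$. Every product along a closed walk of length $l$ at $o$ then maps $v$ to $\gamma^lv$. Since the $\zeta_e$ are invertible,
$$\psi(x)=\gamma^{-l}\zeta_{e_l}\cdots\zeta_{e_1}v$$
does not depend on the choice of walk from $o$ to $x$. Thus $\zeta_{(x,y)}\psi(x)=\gamma\psi(y)$ for every directed edge.

Applying (9) to $\psi(y)$ gives, for each neighbor $x$ of $y$,
$$
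(A-E)\psi(y)=(\gamma^{-1}-\gamma)\psi(x)+\gamma\sum_{w\sim y}\psi(w).
$$
As $|\gamma|<1$, the function $\psi$ takes the same value at all neighbors of $y$. So it has constant values $\psi_0=v$ and $\psi_1$ on the even and odd vertices. With $c=\gamma^{-1}+K\gamma=\alpha_j-E$, these satisfy $(A-E)\psi_0=c\psi_1$ and $(A-E)\psi_1=c\psi_0$. By assumption $-c$ is not an eigenvalue of $A-E$, so $\psi_0=\psi_1$.

We have shown that $Av=\alpha_jv$ and $\zeta_ev=\gamma_jv$ for all $e$. Both (9) and (10) pass to $\mathbb C^m/\mathbb Cv$ with channel $j$ removed, and induction on $m$ finishes the proof. ∎

*Proof of Theorem 5.* Consider a sequence of admissible operators with $\beta\to0$, and suppress the index. Let $E$ now be uniform on $J=[-B-3,B+3]$, and let $\kappa$ be an independent standard Cauchy variable. Put
$$
\eta=\sqrt\beta,\qquad z=E+i\eta,\qquad z'=E'+i\eta',\qquad E'=E+(\eta-\eta')\kappa .
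$$
Choose $0<\eta'<\eta$ so small that $G_o(z')-G_o(E'+i0)\to0$ in probability. Unprimed quantities are evaluated at $z$ and primed ones at $z'$.

Given $(H,E)$, the point $z'$ is distributed by harmonic measure from $z$. So each of $L=\log\xi'_e-\log\xi_e$ and $L=\log G_o'-\log G_o$, defined with analytic branches, satisfies
$$
\langle L\rangle=\langle L^2\rangle=0,\qquad \langle|L|^4\rangle\le C.\tag{14}
$$
The last bound is the M. Riesz theorem. In particular, if either the real or the imaginary part of $L$ tends to zero in measure, so does the other. This remains true when we insert weights depending on $(H,E)$ with bounded total mass.

**Estimates at $z$**

For $e=(x,y)$ put
$$s_x=\operatorname{Im}G_x/|G_x|,\qquad F_e=a_e^2|G_x||G_y|,\qquad t_e=s_xF_es_y\le\beta .$$
The kernel $F$ is modelled on the one used for the vector Dyson equation in [AEK]. We have $|\xi_e|\le\beta$. Also $G_y^{-1}$ and $Z_e^{-1}$ differ by at most $\beta\eta$, and their imaginary parts are at most $-\eta$. Hence $Z_e/G_y$ and $\operatorname{Im}Z_e/\operatorname{Im}G_y$ are both $1+O(\beta)$. The imaginary part of (3) becomes
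$$
\sum_{e\text{ from }x}F_es_y=(1+O(\beta))(s_x-\eta|G_x|)\le2s_x .\tag{15}
$$
From now on, sums are over edges $e=(o,y)$. Since $\mathbb E\operatorname{Im}G_o\le\pi/|J|$, we get $\sum_et_e-s_o^2\to0$ in $L^1$. By Cauchy–Schwarz, (15) and (1),
$$
\mathbb E\Big(\sum_eF_e\Big)^2\le2\,\mathbb E\sum_eF_e\frac{s_o}{s_y}\le4,\qquad
\mathbb E\sum_eF_e\,s_o1_{\{s_y<\delta\}}\le2\delta .\tag{16}
$$

**Comparison of the currents**

Let $\mathbb Q[g]=\mathbb E\sum_et_eg_e$ and $R_e=s_x^2q'_e/t_e$. Then $\mathbb Q[R_{\bar e}]=\mathbb Q[R_e]\le\mathbb Q[1]+o(1)$.

At most $\beta^{-1/2}$ edges leaving a vertex have $q'_e>\sqrt\beta$. So the edges with $\max(q'_e,q'_{\bar e})>\sqrt\beta$ have $\mathbb Q$-measure at most $2\sqrt\beta$. On the remaining edges, (7) gives
$$\log|\xi'_e/\xi_e|^2=\log R_e+\log R_{\bar e}+o(1)$$
uniformly. By (14), the integral of the left side over these edges tends to zero. Hence so does the integral of $\Phi(R_e)+\Phi(R_{\bar e})$. Therefore $R_e\to1$ and $|\xi'_e/\xi_e|\to1$ in $\mathbb Q$-measure. Using (14) again, $\xi'_e/\xi_e\to1$.

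Call $e$ *good* if $|R_e-1|+|\xi'_e/\xi_e-1|$ is below a tolerance that tends to zero so slowly that $\mathbb Q[\text{bad}]\to0$. Fix $c>0$ and work on the event $s_o\ge c$. All limits below are in probability. We have $\sum_{\rm good}q'_e\to1$. Splitting according to whether $s_y<\delta$ and using (16), we also have $\sum_{\rm bad}F_e\to0$. Since $G_oa_e^2Z_e=\xi_e/(1-\xi_e)$, and likewise at $z'$,
$$
G'_o\sum_{\rm good}a_e^2Z'_e=G_o\sum_ea_e^2Z_e+o(1)=(V_o-z)G_o-1+o(1).
$$
Multiply by $e^{-i\vartheta'}$, where $\vartheta'=\arg G_o'$, and take imaginary parts. The left side becomes $\sin\vartheta'\sum_{\rm good}q'_e$, and the term $-1$ contributes $\sin\vartheta'$. Thus
$$\operatorname{Im}\big[e^{-i\vartheta'}(V_o-z)G_o\big]\to0 .$$
The variables $|V_o-E|^{-1}$ and $|G_o|^{-1}$ are tight, the latter by (5). Since $\sin\arg G_o\ge c$, it follows that $\vartheta'-\arg G_o\to0$. By (14), $G'_o/G_o\to1$ on the event $s_o\ge c$.

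**Conclusion**

Put $X=|E-V_o|\operatorname{Im}G_o$ and $X'=\pi|E'-V_o|\rho(E')$. By (3), $X\le s_o(1+2\sum_eF_e)$. So by (16), $X$ is bounded in $L^2$, and the event $s_o<c$ contributes at most $5c$ to its mean. Since $c$ is arbitrary, $\mathbb E(X-X')_+\to0$.

The density of $E'$ is at most $1/|J|$, and the spectrum lies at distance at least one from the complement of $J$. Hence
$$
\mathbb E\int|E-V_o|\,d\mu_{\rm ac}\ge\frac{|J|}\pi\mathbb EX'\ge\frac{|J|}\pi\mathbb EX-o(1)=\mathbb E\int|E-V_o|\,d\mu-o(1).
$$
This proves the theorem. ∎
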